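\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\Sm}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[2][]{\lVert #2\rVert_{#1}}

\title[Operator-valued maximal averages in high dimensions]
{Weak type $(1,1)$ estimates for the noncommutative\\
Hardy--Littlewood maximal operator in high dimensions}
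\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the operator-valued Hardy--Littlewood maximal operator over centered Euclidean balls in $\R^d$ is of weak type $(1,1)$ with constant $O(\log d)$, uniformly in the von Neumann algebra. The previously known bound was $O(d)$. The same estimate holds for the ball averages of every trace-preserving action of $\R^d$. The main ingredients are a log-determinant energy estimate and an iteration of operator geometric means.
\end{abstract}

\maketitle

\section{Introduction}

Averages over Euclidean balls are the model for most maximal operators in harmonic analysis. Let $B_r\subset\R^d$ be the ball of radius $r$ about the origin, and put
\begin{equation}\label{eq:averages}
 A_rf(x)=\frac1{|B_r|}\int_{B_r}f(x-y)\dd y,\qquad r>0.
\end{equation}
For scalar functions, Vitali's lemma shows that $\sup_rA_r|f|$ is of weak type $(1,1)$ with constant $3^d$. Stein and Str\"omberg \cite{SS} lowered the constant to $O(d)$ and asked whether it is bounded independently of the dimension. For cubes the answer is negative, by a theorem of Aldaz \cite{Aldaz}.

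For balls, the linear bound was improved only recently. Spector and Stockdale \cite{SpSt} used an obstacle problem to obtain $O(\log d)$ for the heat maximal operator and deduced $O(\sqrt d\log d)$ for balls. The factor $\sqrt d$ is the exact cost of dominating a ball by a Gaussian. A dimension-free scalar estimate has since been announced in \cite{Leb}.

The noncommutative endpoint theory goes back to the inequalities of Cuculescu \cite{Cucu} for martingales and of Yeadon \cite{Yeadon} for ergodic means; see also Junge and Xu \cite{JX}. Mei \cite{Mei} proved the weak type $(1,1)$ inequality for the averages \eqref{eq:averages} of operator-valued functions. The noncommutative Calder\'on--Zygmund decompositions of Parcet \cite{Parcet} and of Cadilhac, Conde-Alonso and Parcet \cite{CCP} then opened the way to singular integrals. Following work of Lai \cite{Lai}, Cao, Li and Wu \cite{CLW} and Hong, Wang, Wang and Xu \cite{HWWX} have now extended Seeger's theorem \cite{Seeger} on rough kernels in $L\log L$ to this setting.

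These results on averages and singular integrals pass through dyadic cubes, which already costs a factor $2^d$. Much less is known about the true dependence on the dimension. Hong \cite{Hong} obtained dimension-free $L_p$ bounds for $p>1$, together with the operator-valued version of the $O(d)$ weak type bound. To our knowledge the latter has not been improved. A scalar maximal inequality does not formally imply its operator-valued version: there is no pointwise supremum, and one must find a single projection that works for all radii.

In this paper we replace the linear bound by a logarithmic one. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and set
$\A=L_\infty(\R^d)\,\overline\otimes\,\M$ and $\varphi=\int_{\R^d}\dd x\otimes\tau$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $d\geq1$, $f\in L_1(\A)$ and $\lambda>0$, there is a projection $q\in\A$ such that
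\begin{equation}\label{eq:main}
 \sup_{r>0}\norm[\infty]{q(A_rf)q}\leq\lambda,
 \qquad
 \varphi(1-q)\leq C\log(1+d)\,\frac{\norm[1]{f}}{\lambda}.
\end{equation}
\end{theorem}

\begin{remark}
The proof applies to every trace-preserving action of $\R^d$ on a semifinite von Neumann algebra; see Section~\ref{sec:actions}. We do not obtain a dimension-free bound, and we do not know whether the logarithm can be removed for general $\M$. For $\M=\C$, Theorem~\ref{thm:main} is stronger than the estimate of \cite{SpSt} and weaker than the one announced in \cite{Leb}. Neither is used here.
\end{remark}

We describe the proof for $f\geq0$. We first dominate $A_{e^s}f$ by a smoothed average $a(s)$, losing only an absolute constant. This average satisfies a damped wave equation in $s$. We show that the logarithmic gradient of $1+a(s)$ has total energy $O(d\norm[1]{f})$; see Lemma~\ref{lem:energy}. For the heat equation, such a bound would follow by differentiating $\varphi(\log(1+a))$. For balls, the second derivative in $s$ contributes a term of the wrong sign. We control it by a second identity and a differential inequality in the height $\lambda$. This is the step that avoids the loss of $\sqrt d$.

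We then turn the energy bound into an operator inequality. For scalar functions one could apply Littlewood--Paley theory to $\log(1+a)$. This fails for operators, since an inequality between logarithms cannot be exponentiated. Instead, we run an iteration of geometric means starting from $1+a(s)$. The iterates stay below the ordinary convolution averages, and the sum of the squares of their increments is bounded by the energy; see Lemma~\ref{lem:comparison}. After about $\log d$ doublings of the averaging time we reach kernels covered by Yeadon's inequality. The accumulated errors form one positive operator, and a spectral projection of that operator gives $q$.

Several ideas have precedents. The plan of proving $L_2$ estimates at each resolution in logarithmic time, and summing over about $\log d$ resolutions, appears in \cite{SpSt} for the scalar heat semigroup. The geometric mean of an arithmetic and a harmonic mean is studied in \cite{KLL}. Its iteration is a discrete gradient flow in the spirit of De Giorgi's minimizing movements \cite{AGS}.

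Section~\ref{sec:pre} contains the notation and the kernel estimates. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from the two lemmas just described, which are proved in Sections~\ref{sec:energy} and~\ref{sec:comparison}. Section~\ref{sec:actions} treats general actions and kernels. The letters $C,C_1,C_2,\dots$ and the symbol $\lesssim$ always refer to absolute constants. Dependence on the dimension is indicated by writing $C_d$.

\section{Preliminaries}\label{sec:pre}

\subsection{Noncommutative integration}\label{sub:integration}

From now on, $\A$ is any von Neumann algebra with a normal semifinite faithful trace $\varphi$, and $(\alpha_y)_{y\in\R^d}$ is a point-weak$^*$ continuous action by trace-preserving automorphisms. Theorem~\ref{thm:main} is the case $\alpha_yf(x)=f(x-y)$. For $K\in L_1(\R^d)$ we write
\[
 K*f=\int_{\R^d}K(y)\alpha_y(f)\dd y,
 \qquad
 \chi_r=|B_r|^{-1}\one_{B_r},
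 \qquad
 A_rf=\chi_r*f.
\]
We use two standard facts about radial nonincreasing probability densities. They are closed under convolution, and each is an average of the kernels $\chi_r$.

The ideal $\B=L_1(\A)\cap\A$ is a Banach algebra with norm $\norm[1]{\cdot}+\norm[\infty]{\cdot}$. We call $f$ \emph{regular} if $f=\phi*f_0$ with $f_0\in\B_+$ and $0\leq\phi\in C_c^\infty(\R^d)$. In that case $y\mapsto\alpha_y(f)$ is a smooth $\B$-valued function with bounded derivatives. On elements of $\B$ with smooth orbits, put
\[
 \partial_jx=\partial_{y_j}\alpha_y(x)\big|_{y=0},
 \qquad
 \Delta=\sum_{j=1}^d\partial_j^2.
\]
Each $\partial_j$ is a derivation and $\varphi(\partial_jx)=0$, so we may integrate by parts under $\varphi$. By Stone's theorem, convolution with $K$ acts on $L_2(\A)$ as the spectral multiplier $\widehat K$.

\begin{lemma}\label{lem:limit}
Let $(q_n)$ be projections with $\varphi(1-q_n)\leq\delta$. There is a projection $q$ with $\varphi(1-q)\leq2\delta$ such that $qxq\leq4\lambda$ whenever $x\in\A_+$ and $q_nxq_n\leq\lambda$ for all large $n$.
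\end{lemma}

\begin{proof}
Let $Q$ be a weak$^*$ cluster point of $(q_n)$. Lower semicontinuity gives $\varphi(1-Q)\leq\delta$ and $\norm[\infty]{x^{1/2}Q}\leq\lambda^{1/2}$. Take $q=\one_{[1/2,1]}(Q)$. Then $1-q\leq2(1-Q)$, and $q=Qw$ with $\norm[\infty]{w}\leq2$.
\end{proof}

\subsection{Resolvents and Yeadon's inequality}

Let $h_u$ be the heat kernel on $\R^d$, and let
\[
 G_t=\frac1t\int_0^\infty e^{-u/t}h_u\dd u
\]
be the kernel of $(1-t\Delta)^{-1}$. It is a radial nonincreasing probability density with second moment $2dt$. For $u\geq0$ and $0<p\leq1$,
\begin{equation}\label{eq:resolvent}
 G_t\leq e^{2u}G_{te^{2u}},
 \qquad
 \sum_{i\geq1}p(1-p)^{i-1}G_t^{*i}=G_{t/p}.
\end{equation}
The first relation follows from the definition, and the second by taking Fourier transforms.

Yeadon's theorem \cite{Yeadon} (see also \cite{JX}) reads as follows. Let $T$ be a positive, normal, unital, trace-preserving map on $\A$. For $x\in L_1(\A)_+$ and $\lambda>0$, there is a projection $q$ with $\varphi(1-q)\lesssim\norm[1]{x}/\lambda$ and
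$q\bigl(n^{-1}\sum_{i<n}T^ix\bigr)q\leq\lambda$ for all $n\geq1$.

\begin{lemma}\label{lem:yeadon}
For $f\in\B_+$, there is a projection $q_0$ such that
\[
 \varphi(1-q_0)\lesssim\norm[1]{f},
 \qquad
 q_0(G_t*f)q_0\leq1\quad(t>0).
\]
\end{lemma}

\begin{proof}
Let $T$ be convolution with $G_{t_0}$. By \eqref{eq:resolvent}, $G_t*f$ is a convex combination of the Ces\`aro means of $Tf$ whenever $t\geq t_0$. Apply Yeadon's theorem with $\lambda=1/4$, and let $t_0\to0$ using Lemma~\ref{lem:limit}.
\end{proof}

\subsection{A family of kernels}

Assume $d\geq1000$, and fix
\begin{equation}\label{eq:parameters}
 \beta=\frac d{100},\qquad \nu=\beta+2,\qquad N=d+\beta,\qquad\theta=\frac1{8d^2}.
\end{equation}
For $s\in\R$, define $P_s=G_{\theta e^{2s}}$ and
\begin{equation}\label{eq:kernel}
 k_s(y)=\int_0^\infty\beta e^{-\beta u}\chi_{e^{s+u}}(y)\dd u
 =\frac{\beta}{N|B_{e^s}|}\min\bigl\{1,(e^s/|y|)^N\bigr\}.
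\end{equation}
Thus $k_s$ is a radial nonincreasing probability density.

\begin{lemma}\label{lem:kernel}
For $s\in\R$ and $u\geq0$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $\chi_{e^s}\leq101\,k_s$ and $e^{-du}k_s\leq k_{s+u}\leq e^{\beta u}k_s$.
\item $P_s*k_s\leq2k_s$ and $P_s*(1/k_s)\leq4/k_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is read off from \eqref{eq:kernel}. For (ii), we may take $s=0$ by scaling. The distribution $\Delta k_0$ vanishes inside the unit ball, is a negative measure on the unit sphere, and equals $N\nu|y|^{-2}k_0$ outside. Hence
\[
 (1-\theta\Delta)k_0\geq(1-\theta N\nu)k_0\geq k_0/2.
\]
Convolving with $P_0$ gives the first inequality.

Next, $w=1+|y|^N$ satisfies $\Delta w\leq N(N+d)w\leq4d^2w$. Thus $(1-\theta\Delta)w\geq w/2$, and $P_0*w\leq2w$. The second inequality follows because $1/k_0$ is a constant multiple of $\max\{1,|y|^N\}$, which lies between $w/2$ and $w$.
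\end{proof}

The next lemma shows that a resolvent essentially averages the family $(k_s)$ in the parameter $s$. It is important that the constant in (i) is close to one.

\begin{lemma}\label{lem:mixture}
Let $t>0$ and $s\in\R$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item There is a probability density $\kappa_t$ on $\R$, independent of $s$, such that
\[
 \norm[\infty]{\kappa_t}\leq2+\frac1{dt},
 \qquad
 G_{te^{2s}}*k_s\leq\frac\beta{\beta-2}\int_\R\kappa_t(u)k_{s+u}\dd u.
\]
\item If $t\geq1/(8d)$, then
\[
 G_{te^{2s}}*k_s\leq e^4\int_0^\infty\beta e^{-(\beta-2)u}G_{te^{2s+2u}}\dd u.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Again we may take $s=0$. By \eqref{eq:resolvent} and \eqref{eq:kernel},
\begin{equation}\label{eq:dilate}
 G_t*k_0\leq\int_0^\infty\beta e^{-(\beta-2)u}\,G_{te^{2u}}*\chi_{e^u}\dd u.
\end{equation}
Here $G_{te^{2u}}*\chi_{e^u}$ is the $L_1$-normalized dilate, by the factor $e^u$, of $K=G_t*\chi_1$.

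(i) The function $K$ is radial, nonincreasing and of class $C^1$. Writing $\rho=e^v$, we have
\[
 K=\int_\R\mu(v)\chi_{e^v}\dd v,
 \qquad
 \mu(v)=-\rho|B_\rho|K'(\rho),
\]
and $\mu$ is a probability density. Integrating $K-t\Delta K=\chi_1$ over $B_\rho$ gives
\[
 -t|\partial B_\rho|K'(\rho)=\int_{B_\rho}(\chi_1-K)\leq\int_{|y|>\rho}K\leq\frac{1+2dt}{\rho^2}.
\]
Since $|B_\rho|=\rho|\partial B_\rho|/d$, it follows that $\mu\leq2+1/(dt)$.

On $[0,\infty)$, the function $\beta e^{-(\beta-2)u}$ is the convolution of $\beta e^{-\beta u}$ with the measure
\[
 \eta=\delta_0+2e^{-(\beta-2)w}\one_{\{w>0\}}\dd w,
\]
whose mass is $\beta/(\beta-2)$. Hence the right-hand side of \eqref{eq:dilate} equals $\int(\mu*\eta)(u)k_u\dd u$. Take $\kappa_t=\frac{\beta-2}\beta\,\mu*\eta$.

(ii) Fix $x\neq0$. Let $g(\rho)$ be the mean of $G_t$ over $x+\partial B_\rho$, and let $I(\rho)$ be the mean of $e^{y_1/\sqrt t}$ over $\partial B_\rho$. We have $t\Delta G_t\leq G_t$, while $e^{y_1/\sqrt t}$ solves the corresponding equation. Therefore $\rho^{d-1}(g'I-gI')$ is nonincreasing. It vanishes at $0$, so $g\leq G_t(x)I$. Moreover,
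\[
 I(\rho)=\sum_{i\geq0}\frac{(\rho^2/2t)^i}{i!\,d(d+2)\cdots(d+2i-2)}\leq e^{\rho^2/(2dt)}.
\]
Thus $K\leq e^4G_t$ when $t\geq1/(8d)$. Insert this bound in \eqref{eq:dilate}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Until Subsection~\ref{sub:completion}, we assume that $d\geq1000$ and that $f$ is regular, and we work at height $1$. Put
\[
 a(s)=k_s*f,\qquad b(s)=1+a(s),\qquad
 Y_j(s)=e^s\,b(s)^{-1/2}\bigl(\partial_ja(s)\bigr)b(s)^{-1/2}.
\]
The proof rests on two lemmas, which are established in Sections~\ref{sec:energy} and~\ref{sec:comparison}.

\begin{lemma}[Energy lemma]\label{lem:energy}
We have
\[
 \int_\R\sum_{j=1}^d\norm[2]{Y_j(s)}^2\dd s\leq4d\norm[1]{f}.
\]
\end{lemma}

\begin{lemma}[Comparison lemma]\label{lem:comparison}
For $l\geq1$ and $s\in\R$, there are $c_l(s)\in1+\B_+$ and self-adjoint $\xi_l(s)\in\B$, depending continuously on $s$ in the norm of $\B$, with the following properties.
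\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $c_l(s)\leq P_s^{*l}*b(s)$.
\item $\sum_{l\geq1}\norm[2]{\xi_l(s)}^2\leq d^{-2}\sum_j\norm[2]{Y_j(s)}^2$.
\item Put $z_l=c_l^{1/2}\xi_l^2c_l^{1/2}$. For every state $\omega$ on $\A$ and every $i\geq1$,
\[
 \omega(b(s))^{1/2}\leq\omega(c_i(s))^{1/2}+\sum_{l=1}^i\omega(z_l(s))^{1/2}.
\]
\end{enumerate}
\end{lemma}

\subsection{The error operator}

The two lemmas give
\begin{equation}\label{eq:budget}
 d\sum_{l\geq1}\int_\R\norm[2]{\xi_l(s)}^2\dd s\leq4\norm[1]{f}.
\end{equation}
Since $\norm[\infty]{c_l(s)}\leq1+\norm[\infty]{f}$, the expression
\[
 Z=d\sum_{l\geq1}\int_\R z_l(s)\dd s
\]
converges in $L_1(\A)$ to a positive operator. This crude bound on $c_l$ serves only to define $Z$.

Let $q_0$ be the projection from Lemma~\ref{lem:yeadon}, and set
\[
 J=\lceil\log_2d\rceil,\qquad M=1+Jq_0Zq_0.
\]
We first show that $M$ is a common majorant for the ball averages compressed by $q_0$. We then estimate the distribution of $M$.

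\subsection{A common majorant}

We claim that
\begin{equation}\label{eq:majorant}
 q_0(A_rf)q_0\leq C_1M,\qquad r>0.
\end{equation}
It suffices to test this inequality on the states $\omega=\varphi(D\,\cdot)$, where $D=q_0Dq_0\in\B_+$ and $\varphi(D)=1$. Fix such a state, and write
\[
 F(s)=\omega(b(s))^{1/2},\qquad x_l(s)=\omega(z_l(s))^{1/2}.
\]
For $1\leq n\leq J$, let
\[
 p_n=2^{-n},\qquad t_n=\theta/p_n,\qquad
 E_n(s)=\sum_{l\geq1}(1-p_n)^{l-1}x_l(s).
\]
Multiply the inequality in Lemma~\ref{lem:comparison}(iii) by $p_n(1-p_n)^{i-1}$ and sum over $i\geq1$. By Lemma~\ref{lem:comparison}(i), the concavity of the square root and \eqref{eq:resolvent},
\begin{equation}\label{eq:onestep}
 F(s)\leq\omega\bigl(G_{t_ne^{2s}}*b(s)\bigr)^{1/2}+E_n(s).
\end{equation}

Set $\kappa^{(0)}=d\one_{[0,1/d]}$, and $\kappa^{(n)}=\kappa_{t_n}$ for $1\leq n\leq J$. Since $2^J\leq2d$, Lemma~\ref{lem:mixture}(i) gives
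\begin{equation}\label{eq:kappabound}
 \norm[\infty]{\kappa^{(n)}}\leq12\,d\,2^{-n},\qquad0\leq n\leq J.
\end{equation}
For a nonnegative function $H$ on $\R$, define
\[
 \K_nH(s)=\Bigl(\int_\R\kappa^{(n)}(u)H(s+u)^2\dd u\Bigr)^{1/2}.
\]
Each $\K_n$ is monotone, subadditive and positively homogeneous, and it fixes the constants. Put $\varrho=(\beta/(\beta-2))^{1/2}$. By \eqref{eq:onestep} and Lemma~\ref{lem:mixture}(i),
\[
 F\leq\varrho\,\K_nF+E_n,\qquad1\leq n<J.
\]
At the last step we have $t_J\geq1/(8d)$. Lemma~\ref{lem:mixture}(ii) and the choice of $q_0$ therefore give
\[
 F\leq C+E_J.
\]
Iterating these inequalities, we obtain
\[
 \K_0F\leq\varrho^J\Bigl(C+\sum_{n=1}^J\K_0\K_1\cdots\K_{n-1}E_n\Bigr).
\]
Here $\varrho^{2J}\leq\exp(2J/(\beta-2))\lesssim1$. By \eqref{eq:kappabound}, the $n$-th summand is at most $\bigl(24\,d\,p_n\int_\R E_n^2\bigr)^{1/2}$ at every point. The Cauchy--Schwarz inequality now yields
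\begin{equation}\label{eq:chain}
 \sup_s\,(\K_0F(s))^2\lesssim1+Jd\int_\R\sum_{n=1}^Jp_nE_n(s)^2\dd s.
\end{equation}

The sum over $n$ in \eqref{eq:chain} causes no further loss. Indeed, for every integer $i\geq0$,
\[
 \sum_{n\geq1}p_n(1-p_n)^i\leq2\int_0^1(1-p)^i\dd p=\frac2{i+1}.
\]
Hence Hilbert's inequality gives
\[
 \sum_{n=1}^Jp_nE_n(s)^2
 \leq2\sum_{l,l'\geq1}\frac{x_l(s)x_{l'}(s)}{l+l'-1}
 \leq2\pi\sum_{l\geq1}\omega(z_l(s)).
\]
The right-hand side of \eqref{eq:chain} is thus at most $C(1+J\omega(Z))=C\omega(M)$. Finally, Lemma~\ref{lem:kernel}(i) shows that $\chi_{e^s}\leq101e\,k_{s+u}$ for $0\leq u\leq1/d$, so
\[
 \omega(A_{e^s}f)\leq101e\,(\K_0F(s))^2\lesssim\omega(M).
\]
This proves \eqref{eq:majorant}.

\subsection{The exceptional projection}

The kernel $P_s^{*l}*k_s$ is a radial nonincreasing probability density, hence an average of the $\chi_r$. By Lemma~\ref{lem:comparison}(i) and \eqref{eq:majorant},
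\[
 q_0c_l(s)q_0\leq C_2M,\qquad C_2=1+C_1.
\]
Equivalently, $\norm[\infty]{c_l(s)^{1/2}q_0M^{-1/2}}^2\leq C_2$. It follows that
\[
 \varphi\bigl(M^{-1}q_0z_l(s)q_0\bigr)
 =\norm[2]{\xi_l(s)c_l(s)^{1/2}q_0M^{-1/2}}^2
 \leq C_2\norm[2]{\xi_l(s)}^2.
\]
Sum in $l$, integrate in $s$, and apply \eqref{eq:budget}. We get
\[
 \varphi(1-M^{-1})=J\varphi(M^{-1}q_0Zq_0)\leq4C_2J\norm[1]{f}.
\]
The operator $M$ commutes with $q_0$, so $q=q_0\one_{[1,2]}(M)$ is a projection. Since $\one_{(2,\infty)}(M)\leq2(1-M^{-1})$, we conclude that
\begin{equation}\label{eq:regularcase}
 \varphi(1-q)\lesssim\log(1+d)\norm[1]{f},
 \qquad
 q(A_rf)q\leq2C_1\quad(r>0).
\end{equation}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}\label{sub:completion}

\noindent\textit{Step 1.}
Let $f$ be regular. For $d\geq1000$, homogeneity and \eqref{eq:regularcase} give \eqref{eq:main}. For $d<1000$, the kernel $G_1$ is bounded below on $B_1$ by an absolute constant. Hence $\chi_r\lesssim G_{r^2}$, and Lemma~\ref{lem:yeadon} applies directly.

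\medskip
\noindent\textit{Step 2.}
Let $f\in L_1(\A)_+$. Choose smooth probability densities $\phi_n$ supported in $B_{1/n}$, and put $f_n=\phi_n*\min(f,n)$. These elements are regular, and $\norm[1]{f_n}\leq\norm[1]{f}$. Let $q_n$ be the projection given by Step~1 for $f_n$ at height $\lambda/(4e)$.

If $n\geq d/r$, then $\chi_r\leq e\,\chi_{r(1+1/d)}*\phi_n$. For fixed $r$ and $m$, we therefore have
\[
 q_nA_r(\min(f,m))q_n\leq\lambda/4
\]
for all large $n$. Lemma~\ref{lem:limit} provides a projection $q$, with the required trace bound, such that $qA_r(\min(f,m))q\leq\lambda$ for all $r$ and $m$. Letting $m\to\infty$ gives \eqref{eq:main}.

\medskip
\noindent\textit{Step 3.}
A general $f\in L_1(\A)$ is a linear combination, with unimodular coefficients, of four positive elements of norm at most $\norm[1]{f}$. Apply Step~2 to each of them at height $\lambda/4$, and take the infimum of the four projections. \qed

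\section{Proof of the energy lemma}\label{sec:energy}

Primes denote derivatives in $s$. We have $a(s)=\int k_0(y)\alpha_{e^sy}(f)\dd y$, and $k_0$ has finite moments of all orders below $\beta$. Hence $a$ and its spatial derivatives are twice continuously differentiable in $s$, with values in $\B$. Lemma~\ref{lem:kernel}(i) gives
\begin{equation}\label{eq:harnack}
 -d\,a\leq a'\leq\beta a.
\end{equation}

\subsection{The equation}

For a bounded function $H$ of $s$, define
\[
 \Sm H(s)=\int_0^\infty\nu e^{-\nu u}H(s+u)\dd u,
 \qquad\text{so that}\qquad
 (\Sm H)'=\nu(\Sm H-H).
\]
Put $\gamma=2(d+\nu)$.

\begin{lemma}\label{lem:equation}
We have
\begin{equation}\label{eq:pde}
 a''+(d+2)a'=e^{2s}\Delta a+\gamma(\Sm a-a).
\end{equation}
The functions $a'$, $e^s\partial_ja$ and $\Sm a-a$ belong to $L_2(\R;L_2(\A))$. The first two tend to zero in $L_2(\A)$ as $s\to\pm\infty$.
\end{lemma}

\begin{proof}
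Fix a frequency $\zeta\in\R^d$, and write $\rho=e^s|\zeta|$ and $D=\partial_s$. Let $U(s)=\widehat{\chi_{e^s}}(\zeta)$ and $V(s)=\widehat{k_s}(\zeta)$. Bessel's equation for the Fourier transform of a ball reads
\[
 D(D+d)U=-\rho^2U.
\]
By \eqref{eq:kernel}, $V(s)=\int_0^\infty\beta e^{-\beta u}U(s+u)\dd u$, and thus $\beta U=(\beta-D)V$. Using $\Sm D=\nu(\Sm-1)$, we compute
\begin{align*}
 -\rho^2V&=\frac\beta\nu\,\Sm D(D+d)U
 =\Bigl(1-\frac2\nu\Sm\Bigr)D(D+d)V\\
 &=D(D+d)V-2(\Sm-1)(D+d)V\\
 &=D^2V+(d+2)DV-2(d+\nu)(\Sm-1)V.
\end{align*}
The spectral theorem now gives \eqref{eq:pde}.

The standard estimates for Bessel functions show that $DV$, $\rho V$ and $\Sm V-V$ are bounded by $C_d\min\{\rho,\rho^{-1}\}$. The remaining assertions follow from the spectral theorem and dominated convergence.
\end{proof}

We shall use all heights $\lambda\geq1$ simultaneously. Set $R=(\lambda+a)^{-1}$ and
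\[
 X=R^{1/2}a'R^{1/2},\qquad
 Y_j=e^sR^{1/2}(\partial_ja)R^{1/2},\qquad
 W=R^{1/2}(\Sm a-a)R^{1/2}.
\]
For $\lambda=1$ this agrees with the earlier definition of $Y_j$. By Lemma~\ref{lem:equation}, the quantities
\[
 \mathsf X(\lambda)=\int_\R\norm[2]{X}^2\dd s,\qquad
 \mathsf Y(\lambda)=\int_\R\sum_j\norm[2]{Y_j}^2\dd s,\qquad
 \mathsf W(\lambda)=\int_\R\norm[2]{W}^2\dd s
\]
are finite, and $\mathsf X(\lambda)=O(\lambda^{-2})$ for our fixed $f$. Since $R^{1/2}aR^{1/2}=1-\lambda R$, inequality \eqref{eq:harnack} becomes
\begin{equation}\label{eq:Xbounds}
 -d(1-\lambda R)\leq X\leq\beta.
\end{equation}

\subsection{The first estimate}

We prove that
\begin{equation}\label{eq:first}
 \mathsf Y(\lambda)+\frac\gamma\nu\mathsf W(\lambda)
 \leq\mathsf X(\lambda)+\frac{2d\norm[1]{f}}\lambda.
\end{equation}
For $x\in\B_+$, let $L(x)=\varphi(\log(1+x/\lambda))$, and put $\Phi(s)=L(a(s))$. Then
\[
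 0\leq\Phi\leq\norm[1]{f}/\lambda,\qquad
 \Phi'=\varphi(Ra'),\qquad
 \Phi''=\varphi(Ra'')-\norm[2]{X}^2.
\]
Since $\varphi(a')=0$, we also have $\Phi'=\varphi((R-\lambda^{-1})a')$, which tends to zero as $s\to\pm\infty$. Integration by parts and the identity $\partial_jR=-R(\partial_ja)R$ give
\[
 e^{2s}\varphi(R\Delta a)=\sum_j\norm[2]{Y_j}^2.
\]
Multiplying \eqref{eq:pde} by $R$ and taking the trace, we obtain
\begin{equation}\label{eq:firstidentity}
 \Phi''+\norm[2]{X}^2+(d+2)\Phi'=\sum_j\norm[2]{Y_j}^2+\gamma\varphi(W).
\end{equation}

To estimate $\varphi(W)$, differentiate $L$ along the segment from $a$ to $\Sm a$. This gives
\[
 L(\Sm a)-L(a)=\int_0^1\varphi\bigl((1+tW)^{-1}W\bigr)\dd t=\varphi(\log(1+W)).
\]
The functional $L$ is concave, so $L(\Sm a)\geq\Sm\Phi$. By Lemma~\ref{lem:kernel}(i), $\Sm a\leq\frac\nu2a$. Hence the spectrum of $1+W$ lies in $(0,\nu/2]$. For $0<1+w\leq\nu/2$,
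\[
 w-\log(1+w)=\int_0^w\frac t{1+t}\dd t\geq\frac{w^2}\nu.
\]
Consequently,
\[
 \varphi(W)\geq\frac1\nu\norm[2]{W}^2+\Sm\Phi-\Phi
 =\frac1\nu\bigl(\norm[2]{W}^2+(\Sm\Phi)'\bigr).
\]
Insert this in \eqref{eq:firstidentity} and integrate in $s$. The boundary terms contribute at most $(d+2+\gamma/\nu)\norm[1]{f}/\lambda$. Since $\gamma/\nu\leq202$, we obtain \eqref{eq:first}.

\subsection{The second estimate}

It remains to bound $\mathsf X$. We now multiply \eqref{eq:pde} by $Ra'R$. From $R'=-Ra'R$ and the trace property,
\[
 \varphi(a''Ra'R)=\tfrac12\bigl(\norm[2]{X}^2\bigr)'+\varphi(X^3).
\]
Write $a_j=\partial_ja$. Integration by parts gives
\[
 e^{2s}\varphi\bigl((\partial_ja_j)Ra'R\bigr)
 =-e^{2s}\varphi(a_jRa_j'R)+2\varphi(XY_j^2).
\]
Differentiating $\norm[2]{Y_j}^2=e^{2s}\varphi(a_jRa_jR)$ gives
\[
 \tfrac12\bigl(\norm[2]{Y_j}^2\bigr)'
 =\norm[2]{Y_j}^2+e^{2s}\varphi(a_jRa_j'R)-\varphi(XY_j^2).
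\]
We combine these identities with \eqref{eq:pde} and integrate in $s$. The boundary terms vanish by Lemma~\ref{lem:equation}, so
\begin{equation}\label{eq:secondidentity}
 (d+2)\mathsf X+\int_\R\varphi(X^3)\dd s
 =\mathsf Y+\int_\R\sum_j\varphi(XY_j^2)\dd s+\gamma\int_\R\varphi(WX)\dd s.
\end{equation}

By the upper bound in \eqref{eq:Xbounds} and by \eqref{eq:first}, the right-hand side is at most
\[
 (1+\beta)\mathsf Y+\gamma\sqrt{\mathsf W\mathsf X}
 \leq\bigl(1+\beta+\sqrt{\gamma\nu}\bigr)\Bigl(\mathsf X+\frac{2d\norm[1]{f}}\lambda\Bigr).
\]
For $d\geq1000$, we have $1+\beta\leq0.011d$, $\nu\leq0.012d$ and $\gamma\leq2.024d$. The first factor is therefore at most $d/4$.

On the left-hand side, the cubic term can cancel almost all of $(d+2)\mathsf X$. What survives is a derivative in the height. Indeed, the lower bound in \eqref{eq:Xbounds} gives
\[
 \varphi(X^3)\geq-d\norm[2]{X}^2+d\lambda\varphi(XRX),
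\]
and $\partial_\lambda R=-R^2$ gives
\[
 \partial_\lambda\norm[2]{X}^2=\partial_\lambda\varphi(Ra'Ra')=-2\varphi(XRX).
\]
Thus the left-hand side of \eqref{eq:secondidentity} is at least $-\frac d2\lambda\,\partial_\lambda\mathsf X$. Differentiation under the integral is justified because $a'\in L_2(\R;L_2(\A))$. We have shown that
\[
 -\lambda\,\partial_\lambda\mathsf X\leq\frac12\mathsf X+\frac{d\norm[1]{f}}\lambda,
 \qquad\text{that is,}\qquad
 \partial_\lambda\bigl(\lambda^{1/2}\mathsf X\bigr)\geq-d\norm[1]{f}\lambda^{-3/2}.
\]
Integrating over $[1,\infty)$ and using $\mathsf X(\lambda)=O(\lambda^{-2})$, we get $\mathsf X(1)\leq2d\norm[1]{f}$. Then \eqref{eq:first} gives $\mathsf Y(1)\leq4d\norm[1]{f}$. This proves Lemma~\ref{lem:energy}. \qed

\section{Proof of the comparison lemma}\label{sec:comparison}

Fix $s$, and abbreviate $P=P_s$, $k=k_s$, $a=a(s)$, $b=b(s)$ and $R=b^{-1}$. For $u,w\in1+\B_+$, define
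\begin{equation}\label{eq:defE}
 \E(u,w)=\varphi\bigl(u^{-1}(P*w)-1\bigr)+\varphi\bigl(u\,(P*w^{-1})-1\bigr).
\end{equation}
Both arguments of $\varphi$ belong to $\B$. Since $P$ is even and $\alpha$ preserves the trace, $\E(u,w)=\E(w,u)$. Moreover,
\[
 \E(u,w)=\int P(z)\,\varphi(\Lambda_z+\Lambda_z^{-1}-2)\dd z\geq0,
 \qquad
 \Lambda_z=u^{-1/2}\alpha_z(w)u^{-1/2}.
\]

\subsection{The initial energy}

We show that
\begin{equation}\label{eq:initial}
 \E(b,b)\leq d^{-2}\sum_j\norm[2]{Y_j}^2.
\end{equation}
We first need the inequalities
\begin{equation}\label{eq:A2}
 P*b\leq2b,\qquad P*R\leq4R.
\end{equation}
The first is immediate from Lemma~\ref{lem:kernel}(ii). For the second, fix $z\in\R^d$ and put
\[
 w_z=1+\int\frac{k(y)^2}{k(y-z)}\,\alpha_y(f)\dd y.
\]
Then
\[
 \begin{pmatrix}\alpha_z(b)&b\\ b&w_z\end{pmatrix}
 =\begin{pmatrix}1&1\\1&1\end{pmatrix}
 +\int\begin{pmatrix}k(y-z)&k(y)\\ k(y)&k(y)^2/k(y-z)\end{pmatrix}\otimes\alpha_y(f)\dd y\geq0.
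\]
Taking the Schur complement gives $b\,\alpha_z(R)\,b\leq w_z$. By Lemma~\ref{lem:kernel}(ii), $\int P(z)w_z\dd z\leq4b$, and \eqref{eq:A2} follows.

For $u=w=b$, the two terms in \eqref{eq:defE} are equal. Also, $P*b-b=\theta e^{2s}P*\Delta a$. Integrating by parts, we obtain
\begin{align*}
 \E(b,b)&=2\theta e^{2s}\sum_j\varphi\bigl(R(\partial_ja)R\,(P*\partial_ja)\bigr)\\
 &=2\theta\sum_j\int P(z)\,\varphi\bigl(Y_jV_z\alpha_z(Y_j)V_z^*\bigr)\dd z,
 \qquad V_z=R^{1/2}\alpha_z(b^{1/2}).
\end{align*}
The trace in the last integral has modulus at most $\norm[2]{Y_jV_z}\norm[2]{V_z\alpha_z(Y_j)}$. By \eqref{eq:A2},
\begin{align*}
 \int P(z)\norm[2]{Y_jV_z}^2\dd z
 &=\varphi\bigl(Y_jR^{1/2}(P*b)R^{1/2}Y_j\bigr)\leq2\norm[2]{Y_j}^2,\\
 \int P(z)\norm[2]{V_z\alpha_z(Y_j)}^2\dd z
 &=\varphi\bigl(Y_jb^{1/2}(P*R)b^{1/2}Y_j\bigr)\leq4\norm[2]{Y_j}^2.
\end{align*}
Since $2\sqrt8\,\theta\leq d^{-2}$, the Cauchy--Schwarz inequality proves \eqref{eq:initial}.

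\subsection{One step of the iteration}

Let $w\in1+\B_+$, and put $S=P*w$ and $T=P*w^{-1}$. Operator convexity of the inverse gives $1\leq T^{-1}\leq S$. Define $\Gamma(w)$ to be the geometric mean of $S$ and $T^{-1}$:
\[
 v=\Gamma(w)=T^{-1/2}\bigl(T^{1/2}ST^{1/2}\bigr)^{1/2}T^{-1/2}.
\]
Then $vTv=S$. Since $T^{1/2}ST^{1/2}\geq1$, we also have
\begin{equation}\label{eq:below}
 1\leq T^{-1}\leq\Gamma(w)\leq P*w.
\end{equation}
In particular, $v\in1+\B_+$, and
\[
 \widetilde S:=v^{-1/2}Sv^{-1/2}=v^{1/2}Tv^{1/2}\geq1.
\]
For any $u\in1+\B_+$, put $\Lambda=v^{-1/2}uv^{-1/2}$. By \eqref{eq:defE},
\begin{equation}\label{eq:gain}
\begin{split}
 \E(u,w)-\E(v,w)
 &=\varphi\bigl((u^{-1}-v^{-1})S\bigr)+\varphi\bigl((u-v)T\bigr)\\
 &=\varphi\bigl(\widetilde S(\Lambda+\Lambda^{-1}-2)\bigr)
 \geq\norm[2]{\Lambda^{1/2}-1}^2.
\end{split}
\end{equation}
The last step uses $t+t^{-1}-2\geq(\sqrt t-1)^2$ for $t>0$.

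\subsection{Proof of Lemma~\ref{lem:comparison}}

Set $c_{-1}=c_0=b$. For $l\geq1$, define
\[
 c_l=\Gamma(c_{l-1}),\qquad
 \xi_l=\bigl(c_l^{-1/2}c_{l-2}\,c_l^{-1/2}\bigr)^{1/2}-1.
\]
These elements are obtained from $b(s)$ by finitely many products, inverses, square roots and convolutions with $P_s$. The map $s\mapsto P_s$ is continuous in $L_1(\R^d)$. Holomorphic functional calculus in the unitization of the ideal $\B$ then shows that $\xi_l\in\B$, and that $c_l$ and $\xi_l$ depend continuously on $s$.

Assertion (i) follows from \eqref{eq:below} by induction. For (ii), apply \eqref{eq:gain} with $u=c_{l-2}$ and $w=c_{l-1}$. The symmetry of $\E$ gives
\[
 \norm[2]{\xi_l}^2\leq\E(c_{l-2},c_{l-1})-\E(c_{l-1},c_l).
\]
The right-hand side telescopes and $\E\geq0$. Thus $\sum_l\norm[2]{\xi_l}^2\leq\E(b,b)$, and \eqref{eq:initial} proves (ii).

For (iii), observe that $c_{l-2}=c_l^{1/2}(1+\xi_l)^2c_l^{1/2}$. The triangle inequality for the seminorm $x\mapsto\omega(x^*x)^{1/2}$ gives
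\[
 \omega(c_{l-2})^{1/2}\leq\omega(c_l)^{1/2}+\omega(z_l)^{1/2}.
\]
Add these inequalities over all $l\in\{1,\dots,i\}$ with the same parity as $i$. Since $c_{-1}=c_0=b$, assertion (iii) follows. \qed

\section{General actions and kernels}\label{sec:actions}

We end with the general form of the result. Let $\mathfrak K_d$ be the set of complex kernels $K$ on $\R^d$ such that $|K|$ is dominated by a radial nonincreasing probability density.

\begin{theorem}\label{thm:actions}
Let $\A$ be a von Neumann algebra with a normal semifinite faithful trace $\varphi$. Let $\alpha$ be a point-weak$^*$ continuous action of $\R^d$ by trace-preserving automorphisms. For every $f\in L_1(\A)$ and $\lambda>0$, there is a projection $q\in\A$ such that
\[
 \sup_{K\in\mathfrak K_d}\Bigl\|q\Bigl(\int_{\R^d}K(y)\alpha_y(f)\dd y\Bigr)q\Bigr\|_\infty\leq\lambda,
 \qquad
 \varphi(1-q)\leq C\log(1+d)\,\frac{\norm[1]{f}}\lambda,
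\]
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
As in Step~3 of Subsection~\ref{sub:completion}, we may assume that $f\geq0$. Sections~\ref{sec:pre}--\ref{sec:comparison} were written for an arbitrary action. They provide a projection $q$, with the stated trace bound, such that $q(A_rf)q\leq\lambda$ for every $r>0$. By averaging in $r$, we have $q(|K|*f)q\leq\lambda$ for every $K\in\mathfrak K_d$. The matrix
\[
 \begin{pmatrix}q(|K|*f)q&q(K*f)q\\ q(\overline K*f)q&q(|K|*f)q\end{pmatrix}
\]
is positive, and hence $\norm[\infty]{q(K*f)q}\leq\lambda$.
\end{proof}

\begin{remark}
The class $\mathfrak K_d$ contains the heat kernels. It also contains the rough averaging kernels $\Omega(y/|y|)\chi_r(y)$ with $\norm[\infty]{\Omega}\leq1$. Theorem~\ref{thm:actions} applies, for example, to the translation actions on quantum tori and quantum Euclidean spaces, with a constant independent of the deformation. It gives the constant $O(\log d)$ in the noncommutative Wiener maximal ergodic inequality for Euclidean balls, whose general form is due to Hong, Liao and Wang \cite{HLW}.
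\end{remark}

\end{document}
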